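\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{subsection}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{para}[thm]{\bf}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\cone}{cone}
\DeclareMathOperator{\Wh}{Wh}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\old}{\mathrm{old}}
\newcommand{\Iw}{\mathrm{Iw}}
\newcommand{\sub}{\mathrm{sub}}
\newcommand{\quo}{\mathrm{quo}}
\newcommand{\rb}{{\bar\rho}}

\begin{document}

\title[Cohomology below middle degree]{Cohomology of congruence subgroups of $\SL_2(\Z[1/m])$ below middle degree}
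\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $m$ have $s$ prime factors and let $p\geq5$. We prove a congruence subgroup theorem for $\SL_2(\Z[1/m])$ in higher degree: the mod $p$ cohomology of its prime-to-$p$ congruence tower has trivial action in all degrees up to $s$. This range is optimal. As an application, the integral homology of $\SL_2(\Z[1/m])$ has torsion only at primes dividing $6\prod_{q\mid m}(q^2-1)$. We also obtain a vanishing theorem with torsion coefficients for quaternionic lattices in products of trees. The proof uses the local cohomology of graded Galois deformation rings.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\begin{para}
Let $p\geq 5$ be a prime and $m>1$ a squarefree integer. Let $\Sigma$ be the set of prime factors of $m$, which may contain $p$, and put $s=|\Sigma|$. The group
\[\Gamma_m=\SL_2(\Z[1/m])\subseteq \SL_2(\mathbb R)\times\prod_{v\in\Sigma}\SL_2(\Q_v)\]
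is an irreducible lattice in a product of $s+1$ groups of rank one. It is the analogue of a Hilbert modular group of degree $s+1$, with all half planes but one replaced by trees. Cusp forms contribute to its cohomology in degree $s+1$, which we call the middle degree by analogy.

Pan \cite{Pan26} showed that the rational completed cohomology of a Hilbert modular variety is small below the middle degree, in the sense of Gelfand--Kirillov dimension. One would like to know more: that the action on such groups is trivial, even with torsion coefficients, and what the groups are. In degree one this comes from Serre's solution of the congruence subgroup problem \cite{Ser70}. Here we treat all degrees for the groups $\Gamma_m$.
\end{para}

\begin{para}
For $N$ prime to $m$, let $\Gamma_m(N)\subseteq\Gamma_m$ consist of the matrices that are scalar modulo $N$. For a finite set $Q$ of primes not dividing $mp$, put
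\[\tilde H^i_Q=\varinjlim_N H^i(\Gamma_m(N),\F_p),\]
where $N$ runs over the integers with all prime factors in $Q$. This is a smooth representation of $\prod_{q\in Q}\SL_2(\Q_q)$.
\end{para}

\begin{thm}\label{MT}
For $i\leq s$, the group $\prod_{q\in Q}\SL_2(\Q_q)$ acts trivially on $\tilde H^i_Q$. Hence for $N$ prime to $mp$ and $i\le s$, the group $\Gamma_m$ acts trivially on $H^i(\Gamma_m(N),\F_p)$, and this space depends only on the set of prime factors of $N$.
\end{thm}

The statement fails for $i=s+1$ because of the forms that are new at every prime of $\Sigma$. The theorem leads to formulas and bounds for the cohomology itself.

\begin{thm}\label{betti}
Let $N$ be prime to $mp$. Let $n$ be the number of primes $q\mid N$ with $q^2\equiv1\bmod p$, and $n_\pm$ the number of primes $q\mid m$ with $q\equiv\pm1\bmod p$. For $i\leq s$, the dimension of $H^i(\Gamma_m(N),\F_p)$ is at most the coefficient of $t^i$ in
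\[(1+t^2)\Big(\frac{1+t^3}{1-t^2}\Big)^{n}\Big(1+\frac{t^2}{1-t}\Big)^{n_+}\Big(1+\frac{t^3}{1-t}\Big)^{n_-}.\]
Equality holds if $n_+=n_-=0$.
\end{thm}

\begin{cor}\label{integral}
After inverting $6\prod_{q\mid m}(q^2-1)$, the groups $H_i(\Gamma_m,\Z)$ are free for all $i$, and they vanish unless $i\in\{0,2,s+1\}$.
\end{cor}

There is also a cocompact version. Let $\cO_B$ be a maximal order in the definite quaternion algebra over $\Q$ of prime discriminant $r\nmid mp$. The group $\Delta_m$ of norm one units in $\cO_B[1/m]$ acts cocompactly on a product of $s$ trees. Define $\Delta_m(N)$ as above.

\begin{thm}\label{quat}
Suppose that $r^2\not\equiv1\bmod p$ and that $N$ is prime to $mpr$. Then $\Delta_m$ acts trivially on $H^i(\Delta_m(N),\F_p)$ for $i<s$. If moreover $p\nmid q^2-1$ for all primes $q\mid mN$, then $H^i(\Delta_m(N),\F_p)=0$ for $0<i<s$.
\end{thm}

\begin{para}
The rational cohomology of these groups is well understood, and the difficulty is torsion. The homology of $\Gamma_m$ was computed for $s=1$ in \cite{AN98}, for small $m$ by machine in \cite{BE14}, and in degree two for $6\mid m$ in \cite{Hut16}. See \cite{Pic26,APRV26} for recent work in low degree, and \cite{Hut21} for $H_3(\SL_2(\Q))$. We know of no earlier result like Theorem \ref{MT} in arbitrary degree. For $\SL_n(\Z)$ with $n$ large compared with the degree, trivial action is a theorem of Calegari--Emerton \cite{CE16}, and Calegari \cite{Cal15} used it much as we do in \S3.1. For the groups $\Delta_m$, see \cite{Rap26} for the status of the congruence subgroup problem.

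We do not treat the coefficient primes $2$ and $3$, levels divisible by $p$, or base fields other than $\Q$. So our results do not imply those of \cite{Pan26}.
\end{para}

\begin{para}
The action on the trees reduces Theorem \ref{MT} to the exactness of a cube of degeneracy maps between modular curves. This is a form of Ihara's lemma for $s$ primes at once (Theorem \ref{ihara}). By $q$-expansions it becomes a statement about two cubes of Hecke algebras. We identify these with deformation rings, and the total complexes with Koszul complexes.

The hard case is that of a reducible residual representation, where the Hecke algebras need not be Gorenstein \cite{WWE21}. There the deformation ring is graded, the Hecke algebra is its weight zero part, and the Koszul complexes need not be exact. We show that the weights in these complexes lie in an interval just short enough to force exactness in weight zero. This takes the place of the Kodaira vanishing theorem used in \cite{Pan26}.

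Several ideas are borrowed. Deducing flatness from finiteness and a presentation is an argument of B\"ockle and Khare--Wintenberger \cite{KW09}. The grading comes from \cite{BC09,WE18}. The interval is the one known from modules of covariants \cite{VdB91}. Our local modules are the rank one case of the coherent Springer sheaf \cite{Hel23,Zhu20}.
\end{para}

Notation: $k=\overline\F_p$ and $\cO=W(k)$. The $p$-adic and mod $p$ cyclotomic characters are $\epsilon$ and $\omega$, and $G_v$ is a decomposition group at $v$. The Galois representation of a weight two eigenform with trivial character has determinant $\epsilon$.

\section{Proof of main result}

\subsection{Recollection of results on deformation rings}

\begin{para}
Fix $Q$. Put $\Sigma'=\Sigma\setminus\{p\}$ and $s'=|\Sigma'|$. Let $G$ be the Galois group of the maximal extension of $\Q$ unramified outside $\Sigma\cup Q\cup\{p,\infty\}$. Let $\rb:G\to\mathrm{GL}_2(k)$ be the semisimple representation of a weight two eigenform on $\Gamma_0(mN)$, cuspidal or not, where $N$ has its prime factors in $Q$. We assume
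\begin{equation}\label{H}
Q\neq\emptyset\quad\text{or}\quad\rb\text{ is irreducible.}
\end{equation}
Until \S2.5 we also assume that $\rb|_{G_p}$ is reducible if $p\mid m$. All lifts below have determinant $\epsilon$. Deformation rings are formed over a finite residue field and then extended to $\cO$.

If $\rb$ is irreducible, let $R$ be its universal deformation ring, with a chosen universal lift and the trivial grading.

If $\rb$ is reducible, write $\rb=\bar\chi_1\oplus\bar\chi_2$ with $\bar\chi_2$ unramified at $p$. Let $R$ represent the lifts in which a fixed complex conjugation $c_\infty$ is diagonal. Conjugation by the diagonal torus gives an action of $\mathbb G_m$ on $R$ and on the local lifting rings. In the universal lift $\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)$ the entries $a,d$ have weight $0$, while $b$ has weight $1$ and $c$ has weight $-1$. We write $M_j$ for the weight $j$ part of a finite equivariant module $M$, and pass freely between $M$ and $\bigoplus_jM_j$.

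In both cases $R_0$ is topologically generated by traces. In the reducible case this is because $a(g)$ and $d(g)$ are the elements $(\tr g\pm\tr c_\infty g)/2$, and $b(g)c(h)=a(gh)-a(g)a(h)$.
\end{para}

\begin{prop}\label{pres}
Let $R^{\mathrm{loc}}$ be the completed tensor product of the lifting rings of $\rb|_{G_v}$ for $v\in\Sigma'\cup\{p\}$. Then $R=R^{\mathrm{loc}}[[\underline y]]/(\underline f)$ for finite sequences $\underline y,\underline f$ as follows.
\begin{enumerate}
\item If $\rb$ is irreducible, then $\#\underline f-\#\underline y=3s'+4$.
\item If $\rb$ is reducible, the $y_i$ and $f_i$ are homogeneous of weights $-1,0,1$, and $\#\underline f-\#\underline y=s'+1$ in each of these weights.
\end{enumerate}
\end{prop}

\begin{proof}
Consider the restriction maps $\theta^1:Z^1(G)\to\bigoplus_v Z^1(G_v)$ and $\theta^2:H^2(G)\to\bigoplus_v H^2(G_v)$ with coefficients in $\ad^0\rb$. In the reducible case we use only global cocycles vanishing at $c_\infty$. The usual obstruction argument \cite[\S4.1]{Kis07} presents the global lifting ring with $\dim\ker\theta^1$ variables and $\dim\operatorname{coker}\theta^1+\dim\ker\theta^2$ relations, some of which may be zero. Since $\mathbb G_m$ is linearly reductive, it applies weight by weight.

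By Poitou--Tate duality $\theta^2$ is onto if $Q\ne\emptyset$ or $H^0(G,\ad^0\rb(1))=0$. The latter holds for irreducible $\rb$, as $\omega^2\neq1$.

It remains to compute $\dim Z^1-\dim H^2$ from the Euler characteristic formulas. For irreducible $\rb$ it is $5$ for $G$, $6$ for $G_p$ and $3$ for the other $G_v$. Three more relations remove the framing variables. For reducible $\rb$ it is, in each weight, $1$ for $G$, $2$ for $G_p$ and $1$ for the other $G_v$.
\end{proof}

\begin{para}\label{atp}
Next we impose a condition at $p$. Call a representation of $G_p$ \emph{ordinary} if it has a stable line with unramified quotient $\lambda$, and put $U_p=\lambda(\mathrm{Frob}_p)$.

Suppose $\rb|_{G_p}$ is reducible. Then it is ordinary, and so is every weight two eigenform of level $mN$ lifting $\rb$. An ordinary lift is given by a line, a character $\lambda$ and a cocycle with values in $\epsilon\lambda^{-2}$. Over the deformation ring $\Lambda$ of $\lambda$, local duality shows that $R\Gamma(G_p,\epsilon\lambda^{-2})$ is the complex $(U_p^2-1,0):\Lambda^2\to\Lambda$ in degrees $1,2$. So the ordinary lifting ring is
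\[A_p^{\Iw}=S_p/(\nu(U_p^2-1)),\]
where $S_p$ is a power series ring in five variables. These are the line, $\lambda$, a coboundary, and the two coordinates of $\Lambda^2$, the first of which is $\nu$. If $\rb$ is reducible their weights are $-1,0,1,1,1$. (In general $\nu$ or $U_p^2-1$ may be a unit.) Put $A_p^{\old}=S_p/(\nu)$. When $\lambda^2=1$, the coordinate $\nu$ is up to a unit the valuation of the Kummer class. So the points of $A_p^{\old}$ in characteristic zero are the crystalline ordinary lifts.

If $\rb|_{G_p}$ is irreducible, let $A_p^{\old}$ be the finite flat lifting ring. It is a power series ring in four variables \cite{Ram93}. Put $S_p=A_p^{\old}[[\nu]]$.

Let $R'$ be the quotient of $R$ defined by $A_p^{\Iw}$ in the first case and by $A_p^{\old}$ in the second.
\end{para}

\begin{thm}\label{known}
\hspace{2em}
\begin{enumerate}
\item $R'_0$ is finite over $\cO$. Its irreducible points in characteristic zero come from weight two cusp forms.
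\item If $\rho$ is such a point, then $H^1_g(G,\ad^0\rho)=0$.
\item If $\psi$ has finite order, then $H^2(G,\overline\Q_p(\psi\epsilon^2))=0$.
\item The Hecke polynomial of a weight two newform at a prime not dividing the level has distinct roots.
\end{enumerate}
\end{thm}

\begin{proof}
(1) Suppose $\rb$ is irreducible. Its inertial characters at $p$ have ratio of order $p\pm1>2$, so $\rb$ stays irreducible over the quadratic subfield of $\Q(\zeta_p)$. The claim is then the $R=\T$ theorem of Wiles, Taylor--Wiles and Diamond for flat or ordinary deformations \cite{Dia96}.

Suppose $\rb$ is reducible. We use \cite[Theorem 5.1.2]{Pan22}, which extends \cite{SW99}. It concerns pseudo-deformations of an odd $1+\bar\chi$, with $\bar\chi|_{G_p}\neq1$, that have a fixed de Rham determinant and are reducible on $G_p$. It says that their universal ring is finite over the Iwasawa algebra, and that its irreducible ordinary points of regular de Rham weight are modular. Up to twist, $R_0'$ is a quotient of one fibre over the Iwasawa algebra.

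(2) By \cite{NT23,Tho22}, the group $H^1_f(\Q,\ad^0\rho)$ vanishes if $\rho$ is irreducible over $\Q(\zeta_{p^\infty})$. This holds here, because a form that is semistable at $p$ has no complex multiplication by $\Q(\sqrt{-p})$. The local components of a cusp form are generic, so $H^1_f=H^1_g$ \cite[\S1]{NT23}.

Part (3) is due to Soul\'e \cite{Sou79}, and (4) to Coleman--Edixhoven \cite{CE98}.
\end{proof}

\begin{cor}\label{reduced}
The ring $R'_0[1/p]$ is reduced. Its reducible points have the form $\epsilon\psi^{-1}+\psi$, with $\psi$ of finite order and unramified at $p$. The module $R'_{-1}$ vanishes at these points.
\end{cor}

\begin{proof}
At an irreducible point, a tangent vector of $R_0'$ lifts to a first order deformation of $\rho$ satisfying the condition at $p$. For reducible $\rb$ this holds because some $b(g)c(h)$ is invertible there, so that $\operatorname{Spec}\bigoplus R'_j$ is a $\mathbb G_m$-torsor near the point. The deformation is semistable at $p$, hence trivial by Theorem \ref{known}(2).

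A reducible point $x$ kills all $b(g)c(h)$, so it comes from a diagonal lift $\epsilon\psi^{-1}\oplus\psi$. The character $\psi$ is unramified at $p$, hence of finite order. The $R_0'$-module $R'_{-1}$ is generated by the $c(g)$. So a linear form on its fibre at $x$ gives a cocycle with values in $\psi^2\epsilon^{-1}$, and is determined by this cocycle. Its class is trivial at $p$ by ordinarity. At the other primes the local $H^1$ vanishes. By Poitou--Tate duality and Theorem \ref{known}(3), the class is zero. As the cocycle vanishes at $c_\infty$, it is zero too.

Thus $R'_{-1}$ vanishes at $x$. Near $x$, the ring $R'_0$ is therefore a quotient of the deformation ring of characters unramified at $p$. This is the group ring of a finite group.
\end{proof}

\subsection{A vanishing lemma}

\begin{para}
Let $P$ be the sum of the weight spaces of
\[\cO[[x_1,\dots,x_\alpha,b_1,\dots,b_\beta,c_1,\dots,c_\gamma]],\]
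where $\beta,\gamma\geq1$ and the $x_i,b_i,c_i$ have weights $0,1,-1$. For a complex $F$ of graded $P$-modules put
\[E(F)=R\Gamma_{(c)}(F)_0,\qquad \check F=\cone(E(F)\to F_0).\]
We call a complex \emph{a lattice} if it is quasi-isomorphic to a finite free $\cO$-module in degree zero. The notations $D^{\le0}$ and $D^{\geq0}$ refer to cohomological degrees.
\end{para}

\begin{lem}\label{window}
Let $F$ be a complex of finite graded free $P$-modules in homological degrees $[0,\alpha+\beta+\gamma-1]$, whose generators have weights in $[-\gamma,\beta-1]$. Suppose that $H_*(F)$ is killed by a graded ideal $I$ such that $(P/I)_0$ is finite over $\cO$.
\begin{enumerate}
\item If the generators of weight $-\gamma$ lie in degrees $\geq\gamma$, then $\check F$ is a lattice and $H_0(F_0)\to H_0(\check F)$ is onto.
\item If they lie in degrees $\leq\alpha+\gamma$, then $F_0$ is a lattice.
\end{enumerate}
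\end{lem}

\begin{proof}
The only local cohomology of $P$ along $(c)$ is $H^\gamma_{(c)}(P)$. It has weights $\geq\gamma$, and its weight $\gamma$ part is $\cO[[x]]$. So $E(F)$ is a complex of free $\cO[[x]]$-modules, with one basis element in homological degree $j-\gamma$ for each generator of weight $-\gamma$ in degree $j$. By the hypothesis on $I$, the homology of $E(F)$, $F_0$ and $\check F$ is finite over $\cO$.

We claim that $\check F\otimes^{\mathbb L}k\in D^{\geq0}$. On the support of $F\otimes k$ the $x_i$ and the $b_ic_j$ are nilpotent. Hence outside $V(c)$ this support lies in $V(x,b)$, and $\check F\otimes^{\mathbb L}k$ is the weight zero part of
\[\cone\big(R\Gamma_{(x,b,c)}(F\otimes k)\to R\Gamma_{(x,b)}(F\otimes k)\big).\]
Now $R\Gamma_{(x,b)}(P\otimes k)$ has weights $\leq-\beta$, and the generators of $F$ have weights $<\beta$. So the second term vanishes in weight zero. The first term lies in $D^{\geq1}$, because $R\Gamma_{(x,b,c)}(P\otimes k)$ is concentrated in degree $\alpha+\beta+\gamma$. This proves the claim.

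A bounded complex in $D^{\leq0}$ with finitely generated cohomology is a lattice if its reduction lies in $D^{\geq0}$. In case (1) we have $E(F)\in D^{\leq0}$, which gives both assertions. In case (2), $E(F)\otimes k$ is a complex of free $k[[x]]$-modules in homological degrees $\leq\alpha$, with homology of finite length. It equals its local cohomology along $(x)$, so it lies in $D^{\geq0}$. By the claim, so does $F_0\otimes k$.
\end{proof}

\subsection{Two cubes of deformation rings}

\begin{para}
Let $v\in\Sigma'$. The group $\rb(I_v)$ is unipotent. Fix a lift $\phi_v$ of arithmetic Frobenius and a generator $\sigma_v$ of tame inertia. Let
\[\mathbf S=\{\phi\in\mathrm{GL}_2:\det\phi=v\}\times\mathfrak{sl}_2,\]
and let $S_v$ be its completed local ring at $(\rb(\phi_v),\rb(\sigma_v)-1)$. It is a power series ring in six variables. If $\rb$ is reducible, there are two variables in each of the weights $-1,0,1$.

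Let $Z\subseteq\mathbf S\times\mathbb P^1$ classify the triples $(\phi,\nu,\ell)$ with $\phi\ell=\ell$ and $\nu\in\mathfrak n_\ell$. Here $\mathfrak n_\ell$ is the nilradical of the stabilizer of $\ell$, and these lines form the bundle $\cO(-2)$. The scheme $Z$ is smooth and connected, of codimension three. Let $U_v$ be the eigenvalue of $\phi$ on the quotient by $\ell$, and put $t=U_v^2-1$. We regard $\nu$ as a map $\cO_Z(2)\to\cO_Z$.

Let $B_0$ and $B_1$ be the derived pushforwards of $\cO_Z$ and $\cO_Z(2)$ to $\mathbf S$, tensored with $S_v$. Define
\begin{align*}
A_v^{\old}&=\cone(B_1\xrightarrow{\nu}B_0),& A_v^{\Iw}&=\cone(B_1\xrightarrow{\nu t}B_0),\\
A_v^{\sub}&=\cone(B_1\xrightarrow{t}B_1),& A_v^{\quo}&=\cone(B_0\xrightarrow{t}B_0).
\end{align*}
For $v=p\in\Sigma$ we use the same formulas with $B_0=S_p$ and $B_1=\nu S_p$, the map $\nu$ being the inclusion. This agrees with \ref{atp}.
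\end{para}

\begin{lem}\label{local}
Let $v\in\Sigma'$.
\begin{enumerate}
\item Each $A^*_v$ is an $S_v$-module of projective dimension at most $3$.
\item Suppose $\rb$ is reducible. The generators in a minimal resolution of $A_v^*$ have weights in $[-1,1]$. Nonzero weights occur only in degrees $1,2$ for $A_v^{\old}$ and $A_v^{\Iw}$, in degrees $0,1,2$ for $A_v^{\sub}$, and in degrees $1,2,3$ for $A_v^{\quo}$.
\item $A_v^{\old}=S_v[U_v]/(\nu,\,U_v^2-\tr(\phi)U_v+v)$, and the ring $A_v^{\Iw}$ is generated by $U_v$ over $S_v$.
\end{enumerate}
\end{lem}

\begin{proof}
The scheme $Z$ is the zero locus of a regular section of a bundle with graded pieces $\cO(2),\cO(2),\cO$. So the Koszul resolution of $\cO_Z$ is built from $\cO$ in homological degrees $0,1$, from $\cO(-2)$ in degrees $1,2$, and from $\cO(-4)$ in degrees $2,3$.

On $\mathbb P^1$, the spaces $H^0(\cO)$ and $H^1(\cO(-2))$ have weight $0$. The spaces $H^0(\cO(2))$ and $H^1(\cO(-4))$ have weights $-1,0,1$. Therefore $\Tor^{S_v}_*(B_0,k)$ and $\Tor^{S_v}_*(B_1,k)$ lie in degrees $0,1,2$. Nonzero weights occur only in degrees $1,2$ for $B_0$, and only in degrees $0,1$ for $B_1$.

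Taking cones gives (2) and the bound in (1), and shows that $A_v^*\in D^{\leq0}$. Since $\nu$ and $t$ are nonzero on $Z$, each $A_v^*$ is the derived pushforward of a sheaf. So it lies in degree zero.

The same computation for the locus $\nu=0$ shows that $A_v^{\old}$ is free of rank two over $S_v/(\nu)$. The elements $1,U_v$ are a basis where $\phi$ is not scalar. The scalar locus has codimension at least two, so they are a basis everywhere. The kernel of $A_v^{\Iw}\to A_v^{\old}$ is the image of $B_1$. The module $B_1$ is generated by $H^0(\mathbb P^1,\cO(2))$, which maps to the span of the entries of $\nu$. This proves (3).
\end{proof}

\begin{para}
For all $v\in\Sigma$ we obtain exact sequences
\begin{equation}\label{ses}
0\to A_v^{\sub}\to A_v^{\Iw}\to A_v^{\old}\to0,\qquad
0\to A_v^{\old}\xrightarrow{U_v^2-1} A_v^{\Iw}\to A_v^{\quo}\to0 .
\end{equation}
For $v\in\Sigma'$ we have $\nu^2=0$ and $\phi\nu\phi^{-1}=vU_v^{-2}\nu=v\nu$ over $A_v^{\Iw}$. So $\phi_v\mapsto\phi$, $\sigma_v\mapsto1+\nu$ defines a lift of $\rb|_{G_v}$. The local lifting ring and $S_v$ have the same image in $A_v^{\Iw}$.

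For $T\subseteq\Sigma$ put
\[R_T=R\otimes_{R^{\mathrm{loc}}}\Big(\widehat{\bigotimes_{v\in T}}A_v^{\Iw}\ \widehat\otimes\widehat{\bigotimes_{v\in(\Sigma\cup\{p\})\setminus T}}A_v^{\old}\Big),\qquad \T_T=(R_T)_0 .\]
The ring $\T_T$ is generated over $R_0'$ by the $U_v$ with $v\in\Sigma'$, so it is finite over $\cO$. In characteristic zero $U_v$ is a simple root of its quadratic equation. This is clear at Eisenstein and Steinberg points, and otherwise it is Theorem \ref{known}(4). Hence $\T_T[1/p]$ is reduced by Corollary \ref{reduced}. Let $\T_T^c$ be the image of $\T_T$ in the product of the residue fields of its irreducible points of characteristic zero.
\end{para}

\begin{prop}\label{cubes}
Each $\T_T$ is free over $\cO$. Consider the total complexes
\begin{gather*}
\T_\Sigma\to\bigoplus_{|T|=s-1}\T_T\to\cdots\to\T_\emptyset,\\
\T^c_\emptyset\to\bigoplus_{|T|=1}\T^c_T\to\cdots\to\T^c_\Sigma,
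\end{gather*}
formed from the quotient maps and from the maps $U_v^2-1$ respectively. The first has cohomology only at $\T_\Sigma$, the second only at $\T^c_\Sigma$, and both cohomology groups are free over $\cO$.
\end{prop}

\begin{proof}
Let $P=(\widehat\bigotimes_{v\in\Sigma'\cup\{p\}}S_v)[[\underline y]]$. Lift to $P$ the images of the $f_i$ of Proposition \ref{pres}. Choose a label $*_v\in\{\old,\Iw,\sub,\quo\}$ for each $v\in\Sigma$, and take $*_p=\old$ if $p\notin\Sigma$. Let $F^*$ be the tensor product of the Koszul complex of $\underline f$ over $P$ with minimal resolutions of the $A_v^{*_v}$. It has length at most $\#\underline f+3s'+1$, and its homology is a finite $R_\Sigma$-module.

Write $F^T$ for the choice of $\Iw$ on $T$ and $\old$ elsewhere, so that $H_0(F^T)=R_T$. Write $F^{\sub}$ and $F^{\quo}$ for the constant choices on $\Sigma$. By \eqref{ses}, the cube $(F^T)_T$ has total fibre $F^{\sub}$ for the quotient maps. It has total cofibre $F^{\quo}$ for the maps $U_v^2-1$.

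If $\rb$ is irreducible, the length of $F^*$ is at most $\dim P\otimes k$, and $F^*\otimes k$ has homology of finite length. So every $F^*$ is a lattice, and we are done.

Let $\rb$ be reducible, and let $\alpha,\beta,\gamma$ count the variables of $P$ as in \S2.2. By Proposition \ref{pres}, the numbers of $f_i$ of weights $0,1,-1$ are
\[\alpha-s',\qquad\beta-s'-2,\qquad\gamma-s'.\]
So $F^*$ has length at most $\alpha+\beta+\gamma-1$. The resolution at $p$ has generators of weights $0$ and $1$. By Lemma \ref{local}, the generators of $F^*$ have weights in $[-\gamma,\beta-1]$.

A generator of weight $-\gamma$ involves all the $f_i$ of weight $-1$ and none of weight $1$. These account for a degree between $\gamma-s'$ and $\alpha+\gamma-2s'$. It also involves a generator of weight $-1$ at each $v\in\Sigma'$, and one of weight $0$ at $p$. The last has degree $0$ unless $*_p=\quo$. By Lemma \ref{local}(2), the total degree
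\begin{itemize}
\item lies in $[\gamma,\alpha+\gamma]$ for $F^T$,
\item is at most $\alpha+\gamma$ for $F^{\sub}$,
\item is at least $\gamma$ for $F^{\quo}$.
\end{itemize}
So Lemma \ref{window} shows that $F^T_0$, $F_0^{\sub}$, $\check F^T$ and $\check F^{\quo}$ are lattices, and that $\check F^T$ is a quotient of $\T_T$.

It remains to see that $\check F^T=\T_T^c$. At an irreducible point some $c_j$ is invertible, so $E(F^T)$ vanishes there. At a reducible point the $c_j$ act by zero on homology, by Corollary \ref{reduced}, so $\check F^T$ vanishes there. Since $\check F^T$ is torsion-free, the claim follows.
\end{proof}

\subsection{Modular forms}

\begin{para}
For $T\subseteq\Sigma$, consider the weight two forms on $\Gamma_0(N\prod_{v\in T}v)$, for varying $N$ with prime factors in $Q$. We require that the Fourier coefficients $a_n$ lie in $\cO$, and vanish when $n$ is divisible by a prime of $Q$. Let $M(T)$ be the localization of this module at $\rb$. If $p\in T$, we keep only the part on which $U_p$ is invertible. By \eqref{H}, all these forms have $a_0=0$.

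Let $\tilde M(T)$ be the sum of $2^{|\Sigma'\setminus T|}$ copies of $M(T)$. We embed it in $M(\Sigma)$ by $(f,g)\mapsto f(z)+vg(vz)$ at each $v\in\Sigma'\setminus T$, and by the unit root stabilization at $p$ if $p\in\Sigma\setminus T$. Then
\begin{equation}\label{U}
U_v(f,g)=(T_vf+vg,\,-f)\qquad(v\in\Sigma'\setminus T).
\end{equation}
Define $S(T)$ and $\tilde S(T)$ in the same way using cusp forms.
\end{para}

\begin{prop}\label{RT}
The pairing $(h,f)\mapsto a_1(hf)$ gives isomorphisms
\[\tilde M(T)\cong\Hom_\cO(\T_T,\cO),\qquad\tilde S(T)\cong\Hom_\cO(\T^c_T,\cO).\]
\end{prop}

\begin{proof}
In characteristic zero $\tilde M(T)$ has a basis of normalized eigenforms, by Theorem \ref{known}(4). Each of them gives a point of $\T_T$, by local-global compatibility. (For reducible $\rb$, diagonalize $c_\infty$ and rescale the basis over a ramified extension so that the reduction is split.)

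Conversely, an irreducible point comes from a newform by Theorem \ref{known}(1). Remove its Euler factors at $Q$ and stabilize it according to the values of the $U_v$. This gives an eigenform in $\tilde M(T)\otimes\overline\Q_p$. A reducible point gives an Eisenstein series in the same way. It is holomorphic even for $\psi=1$, since $Q\neq\emptyset$.

The ring $\T_T$ is free and reduced, and it is generated by Frobenius traces and the $U_v$. So it acts on $\tilde M(T)$ through Hecke operators, and both have the same rank.

It remains to show that the first map is injective modulo $p$. Let $f$ be a component of an element of the kernel. The operators $U_v-T_v$ of \eqref{U} move $f$ to the first position, up to a unit. So $a_n(f)=0$ for $p\nmid n$, and for all $n$ if $p\in T$. If $p\notin T$ we conclude that $f=0$, because the operator $\theta$ is injective on mod $p$ forms of weight two \cite{Kat77}. The second isomorphism follows from the first, as $\tilde S(T)$ is saturated in $\tilde M(T)$.
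\end{proof}

\subsection{Ihara's lemma for several primes}

\begin{para}
Let $q\in Q$, and let $V$ be a smooth representation of $\PGL_2(\Q_q)$ over $\cO$. Let $\mathrm N_q$ be the upper unipotent subgroup, and $V(\mathrm N_q)$ the kernel of $V\to V_{\mathrm N_q}$. Let $\Wh_q(V)$ consist of the vectors that are fixed by $\left(\begin{smallmatrix}\Z_q^\times&\Z_q\\0&1\end{smallmatrix}\right)$ and killed by $\sum_{j\bmod q}\left(\begin{smallmatrix}1&j/q\\0&1\end{smallmatrix}\right)$. Projection identifies $\Wh_q(V)$ with the eigenspace of the pro-$q$ group
\[J_q=\begin{pmatrix}1+q\Z_q&q^{-1}\Z_q\\0&1\end{pmatrix}\]
for any one nontrivial character of $q^{-1}\Z_q/\Z_q$. Both $V\mapsto V(\mathrm N_q)$ and $\Wh_q$ are exact, since $q\ne p$. By the theory of the Kirillov model \cite[III.1]{Vig96}, we have $V(\mathrm N_q)\cong C_c^\infty(\Q_q^\times)\otimes\Wh_q(V)$.

For $Q'\subseteq Q$ we write $V(\mathrm N_{Q'})$ for the composite of the first functors over $q\in Q'$. We write $\Wh$ for the composite of all the $\Wh_q$. Thus $\Wh V=0$ implies $V(\mathrm N_Q)=0$.
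\end{para}

\begin{para}
For $v\in\Sigma$, let $K_v,K_v'\subseteq\PGL_2(\Q_v)$ be the stabilizers of two adjacent vertices of the tree, and let $K_v^{\Iw}$ be their intersection. Consider the modular curves $Y$ for $\PGL_2$ whose level is one of these three groups at each $v\in\Sigma$, is arbitrary at $Q$, and is maximal elsewhere. Let $X=Y\cup D$ be the compactifications. Stabilizers have order prime to $p$, so we need not distinguish these curves from the corresponding stacks.

For a contravariant functor $\mathcal F$ of these curves, take the direct limit over the level at $Q$. Let $C(\mathcal F)$ be the total complex, in degrees $0,\dots,s$, of the cube whose edge in the direction $v$ is
\[\mathcal F(K_v)\oplus\mathcal F(K'_v)\to\mathcal F(K_v^{\Iw}).\]
It is a complex of smooth representations of $\prod_{q\in Q}\PGL_2(\Q_q)$. For the functors used below, it is the direct sum of its localizations at the various $\rb$.
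\end{para}

\begin{thm}\label{ihara}
Under \eqref{H}, the complex $\Wh C(H^1(Y,k))_\rb$ has cohomology only in degree $s$.
\end{thm}

\begin{proof}
\emph{Step 1: a degenerate case.} In the direction $v$, pullback followed by the two traces has matrix
\[\Phi_v=\begin{pmatrix}v+1&T_v\\T_v&v+1\end{pmatrix}.\]
Suppose $p\mid m$ and $\rb|_{G_p}$ is irreducible. Then $T_p$ is topologically nilpotent, so $\Phi_p$ is invertible. No form lifting $\rb$ is new at $p$. By comparing ranks, the edge in the direction $p$ is an isomorphism, and the complex is acyclic. So we may assume that the hypotheses of \S2.1 hold.

\emph{Step 2: coherent cohomology.} Let $\mathcal X$ be the smooth or semistable model of $X$ over $\cO$ \cite{DR73}, and $\omega_{\mathcal X}$ its dualizing sheaf. Put
\[\Omega=H^0(\mathcal X,\omega_{\mathcal X}(D)),\qquad L=H^1(\mathcal X,\cO_{\mathcal X}).\]
These modules are free, and their formation commutes with reduction. We claim that $\Wh C(\Omega)_\rb$ and $\Wh C(L)_\rb$ have cohomology only in degree $s$, also after reduction modulo $p$.

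First let $p\nmid m$. By the $q$-expansion principle, $\Wh C(\Omega)_\rb$ is the total complex of the inclusions among the $\tilde M(T)$. By Proposition \ref{RT}, it is dual to the first complex of Proposition \ref{cubes}.

For $L$ we use Serre duality and the description of $\Wh_q$ as an eigenspace of $J_q$. They show that $\Wh C(L)_\rb$ is dual to the total complex of the trace maps $\tau_v:\tilde S(T\cup\{v\})\to\tilde S(T)$. As in \cite{Rib84}, we have
\[U_v^2-1=\begin{pmatrix}-1&T_v\\0&-1\end{pmatrix}\tau_v .\]
Indeed both sides kill the forms that are new at $v$, and on old forms the identity follows from \eqref{U} and the formula for $\Phi_v$. The matrix is invertible and commutes with the maps in the other directions. So $\Wh C(L)_\rb$ is isomorphic to the second complex of Proposition \ref{cubes}. This proves the claim for $p\nmid m$.

Now let $p\mid m$. Consider a differential on the special fibre at level $K_p^{\Iw}$ that vanishes on the components through $\infty$. It has no poles at the nodes, so it is the reduction of some $pf(pz)$ and is killed by $U_p$. Hence the $q$-expansion principle holds on the part of $\Omega$ where $U_p$ is invertible.

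At level $K_p$, let $\mu$ be the unit root of $X^2-T_pX+p$ in the localized Hecke algebra. An invertible change of basis replaces the degeneracy maps $f(z)$ and $pf(pz)$ by
\[f^{+}=f(z)-\mu^{-1}pf(pz),\qquad f^-=pf(z)-\mu\, pf(pz).\]
On these $U_p$ acts by $\mu$ and by $p/\mu$. From $\Phi_p$ we get
\[\tau_p f^+=(1-\mu^{-2})(pf,\mu f),\qquad \tau_pf^-=(p^2-\mu^2)(f,\mu^{-1}f).\]
So $f\mapsto f^-$ is a split injection. By ranks, its image is the whole part on which $U_p$ is topologically nilpotent. This part therefore cancels from both complexes. What remains in the direction $p$ is the unit root stabilization for $\Omega$, and the transpose of a unit multiple of $U_p^2-1$ for $L$. The claim follows as before.

\emph{Step 3: comparison.} Let $J$ be the Jacobian of $X$ and $J_D$ the generalized Jacobian, so that $H^1(Y,\F_p)$ is dual to $J_D[p]$.

If $p\nmid m$, then $J_D[p]$ is finite flat over $\cO$. Its Dieudonn\'e module is the logarithmic de Rham cohomology of the special fibre \cite{ABV05}, which is an extension of $L\otimes k$ by $\Omega\otimes k$. Finite flat group schemes of $p$-power order over $\cO$ form an abelian category. The generic fibre and the Dieudonn\'e module are exact and faithful functors on it \cite{Ray74}. Take the level at $Q$ to be a product of pro-$q$ groups normalized by the $J_q$. The sum of the eigenspaces of $J_q$ considered above is cut out by an idempotent with coefficients in $\Z[1/q]$. Applying these idempotents, we deduce the theorem from Step 2.

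If $p\mid m$, all forms lifting $\rb$ are ordinary. So the multiplicative part of $J[p]_\rb$ is its own annihilator for the Weil pairing. The multiplicative parts of $J_D[p]_\rb$ and $J[p]_\rb$ carry the whole Lie algebras of the localized N\'eron models. These Lie algebras are $(\Omega\otimes k)_\rb^\vee$ and $(L\otimes k)_\rb$. We obtain a functorial exact sequence
\[0\to (L\otimes k)_\rb\to H^1(Y,k)_\rb\to(\Omega\otimes k)_\rb\to0,\]
and the theorem again follows from Step 2.
\end{proof}

\begin{proof}[Proof of Theorem \ref{MT}]
We extend scalars to $k$. Let $\mathcal Y$ be the homotopy colimit of the cube of curves $Y$. Explicitly, it is the homotopy quotient by $\PGL_2(\Q)$ of
\[(\mathbb C\setminus\mathbb R)\times\prod_{v\in\Sigma}(\mathcal T_v\times\Z/2)\times\PGL_2(\mathbb A_f^\Sigma)/K^\Sigma .\]
Here $\mathcal T_v$ is the tree, $K^\Sigma$ is the level away from $\Sigma$, and $g$ acts on $\Z/2$ through the valuation of $\det g$. A positive rational number whose valuations are all even is a square. So at principal level $N$, the identity component of $\mathcal Y$ is a classifying space for $\Gamma_m(N)/\pm1$. Hence $\tilde H^i_Q$ is an equivariant direct summand of $\varinjlim H^i(\mathcal Y,k)$.

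There is a spectral sequence converging to the latter, whose rows are $C(H^0(Y,k))$ and $C(H^1(Y,k))$. If $Q\neq\emptyset$, then $\Wh$ kills the first row. So Theorem \ref{ihara} gives
\begin{equation}\label{nondeg}
\tilde H^i_Q(\mathrm N_Q)=0\qquad(i\leq s,\ Q\neq\emptyset).
\end{equation}

We now show that $\tilde H^i_Q(\mathrm N_{Q'})=0$ for $i\leq s$ and all nonempty $Q'\subseteq Q$, by descending induction on $Q'$. Let $q\in Q\setminus Q'$. By the case of $Q'\cup\{q\}$, the group $\mathrm N_q$ acts trivially on $\tilde H^i_Q(\mathrm N_{Q'})$ for $i\le s$. Its conjugates generate $\SL_2(\Q_q)$, so this group acts trivially too. Consider the Hochschild--Serre spectral sequence
\[H^j\Big(\prod_{q\in Q\setminus Q'}\SL_2(\Z_q),\ \tilde H^i_Q(\mathrm N_{Q'})\Big)\Longrightarrow\tilde H^{i+j}_{Q'}(\mathrm N_{Q'}).\]
If $\tilde H^i_Q(\mathrm N_{Q'})\neq0$ for some $i\leq s$, the term with $j=0$ and $i$ minimal survives. This contradicts \eqref{nondeg} for $Q'$, and the induction is complete.

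Taking $Q'=\{q\}$ proves the first assertion. The second follows because the transition maps between levels with the same prime factors have degree prime to $p$.
\end{proof}

\section{Applications}

\subsection{Betti numbers and torsion}

Call a prime $v$ \emph{good} if $v^2\not\equiv1\bmod p$. The prime $p$ is good. Since $p\geq5$, there are infinitely many good primes.

\begin{lem}\label{add}
Let $w\nmid mNp$ be good. Then $H^i(\Gamma_{mw}(N),\F_p)\cong H^i(\Gamma_m(N),\F_p)$ for $i\leq s$.
\end{lem}

\begin{proof}
The group $\Gamma_{mw}(N)$ is the amalgam of two conjugates of $\Gamma_m(N)$ along their intersection. The parahoric subgroups of $\SL_2(\Q_w)$ have pro-order prime to $p$. So by Theorem \ref{MT}, both restriction maps to the intersection are isomorphisms in degrees $\leq s$. Now use the Mayer--Vietoris sequence.
\end{proof}

\begin{prop}\label{sphere}
Suppose all prime factors of $m$ are good. No cusp form of weight two on $\Gamma_0(m)$ is residually reducible. For $i\leq s$, the space $H^i(\Gamma_m,\F_p)$ is one-dimensional if $i\in\{0,2\}$ and is zero otherwise. Moreover $H^2(\Gamma_m,\Q)\neq0$.
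\end{prop}

\begin{proof}
Take $Q=\emptyset$. The only reducible $\rb$ is $\omega\oplus1$. Suppose that a cusp form lifts it. Ribet's lemma \cite{Rib76} gives a nonzero class in $H^1(G,\omega^{-1})$, which is trivial at $p$ by ordinarity. For good $v\neq p$ we have $H^1(G_v,\omega^{-1})=0$. So the class is everywhere unramified. This contradicts Herbrand's theorem, since $p$ does not divide $B_2=1/6$.

By Theorem \ref{ihara}, irreducible $\rb$ contribute only in degree $s+1$. We compute the contribution of $\omega\oplus1$ with coefficients in $\Z_p$. By the first paragraph,
\[H^1(Y)_\rb=\ker\big(\Z_p[D]\to H^2(X)\big).\]
The complex $C(\Z_p[D])$ is the tensor product of the maps $\left(\begin{smallmatrix}1&v\\v&1\end{smallmatrix}\right)$, so it is acyclic. Since each $v+1$ is a unit, $C(H^2(X))$ is quasi-isomorphic to $\Z_p$ in degree zero. The same is true of $C(H^0(Y))$. Hence $H^*(\Gamma_m,\Z_p)_\rb$ is $\Z_p$ in degrees $0$ and $2$, and is zero otherwise.
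\end{proof}

\begin{proof}[Proof of Corollary \ref{integral}]
Let $p\nmid6\prod_{q\mid m}(q^2-1)$. The homology of $\Gamma_m$ over $\Z_{(p)}$ is computed by a complex of finite free modules in degrees $\leq s+1$. So it is free in degree $s+1$ and vanishes above. In degrees $\leq s$, Proposition \ref{sphere} shows that the Betti numbers over $\F_p$ and $\Q$ agree, and that they vanish for $i\neq0,2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{betti}]
Write $m=m_0m_1$, where $m_0$ is the product of the good prime factors. By Lemma \ref{add} we may enlarge $m_0$. So we may assume that Theorem \ref{MT} and Proposition \ref{sphere} apply to $\Gamma=\Gamma_{m_0}$ far beyond the degrees in question. All equivalences below are meant in this range. By Theorem \ref{MT} we may also assume that $N$ is squarefree with no good prime factor.

Let $q^2\equiv1\bmod p$. The group $\PSL_2(\F_q)$ has a cyclic Sylow $p$-subgroup with inertial index two. Its cohomology is the subring $\F_p[x^2]\otimes\Lambda(xy)$ of $\F_p[x]\otimes\Lambda(y)$, where $|x|=2$ and $|y|=1$. So its $p$-completed classifying space $\mathcal B_q$ is $2$-connected. The loop space $\Omega\mathcal B_q$ has Poincar\'e series $(1+t^3)/(1-t^2)$ by \cite[\S5]{BG21}.

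Let $\mathcal P_q$ be the homotopy fibre of the map to $\mathcal B_q$ from the $p$-completed classifying space of the Borel subgroup. If $q\equiv-1$, then $\mathcal P_q=\Omega\mathcal B_q$, whose reduced Poincar\'e series is $t^2/(1-t)$. If $q\equiv1$, the Borel subgroup has cohomology $\F_p[x]\otimes\Lambda(y)$. This is the sum of $H^*(\mathcal B_q)$ and an $H^*(\mathcal B_q)$-module that is free over $\F_p[x^2]$ on $y$ and $x$. By the Eilenberg--Moore spectral sequence, the reduced Poincar\'e series of $\mathcal P_q$ is at most $(t+t^2)/(1-t^2)=t/(1-t)$.

By Proposition \ref{sphere}, the $p$-completion of $B\Gamma$ is that of $S^2$. So its map to $\prod_{q\mid Nm_1}\mathcal B_q$ is null-homotopic. For $e\mid m_1$, the space $B(\Gamma(N)\cap\Gamma_0(e))$ is obtained by base change from the fibration
\[B\Gamma(Nm_1)\to B\Gamma\to\prod_{q\mid Nm_1}B\PSL_2(\F_q).\]
By Theorem \ref{MT}, the monodromy acts trivially on the cohomology of the fibre. The comparison theorem for Serre spectral sequences therefore lets us form the base change after $p$-completion. We get mod $p$ equivalences, compatible in $e$,
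\[B(\Gamma(N)\cap\Gamma_0(e))\simeq S^2\times\prod_{q\mid N}\Omega\mathcal B_q\times\prod_{q\mid e}\mathcal P_q .\]
For $m_1=1$ this is the asserted equality.

In general $\Gamma_m(N)$ acts on $\prod_{q\mid m_1}\mathcal T_q$ with quotient a cube. Cut the cube into the pieces $\prod_{q\mid e}(0,1]\times\prod_{q\nmid e}\{0\}$ for $e\mid m_1$. Each piece contains one vertex, whose stabilizer is conjugate to $\Gamma(N)$ under $\mathrm{GL}_2(\Q)$. The stabilizers of its faces correspond to the groups $\Gamma(N)\cap\Gamma_0(e')$ with $e'\mid e$. So in the spectral sequence of this decomposition, the piece indexed by $e$ contributes
\[H^*\Big(S^2\times\prod_{q\mid N}\Omega\mathcal B_q\Big)\otimes\bigotimes_{q\mid e}H^{*-1}(\mathcal P_q,\mathrm{pt}).\]
Summing over $e$ gives the bound.
\end{proof}

\subsection{Lattices in products of trees}

\begin{proof}[Proof of Theorem \ref{quat}]
We apply Theorem \ref{ihara} to $mr$. Let $Y_0$ denote the curves of level $K_r^{\Iw}$ at $r$, and $Y$ those of level $K_r$. The fibre $\bar Y_0$ of $Y_0$ over $\overline\F_r$ consists of two copies of $\bar Y$ crossing at the supersingular set $\mathcal S$ \cite{DR73}. Since $\bar Y_0$ is affine, the theory of vanishing cycles and the normalization give exact sequences
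\begin{gather*}
0\to H^1(\bar Y_0,k)\to H^1(Y_0,k)\to k^{\mathcal S}(-1)\to0,\\
k^{\mathcal S}\to H^1(\bar Y_0,k)\to H^1(\bar Y,k)^{2}\to0 .
\end{gather*}
They are compatible with changes of level away from $r$.

Let $\varphi$ be a lift of geometric Frobenius at $r$. Then $\varphi^2$ fixes $\mathcal S$ pointwise. The composite $H^1(Y,k)^2\to H^1(\bar Y_0,k)\to H^1(\bar Y,k)^2$ is $\left(\begin{smallmatrix}1&\varphi\\\varphi&1\end{smallmatrix}\right)$. So $\varphi^2-1$ is nilpotent on the kernel and the cokernel of $H^1(Y,k)^2\to H^1(\bar Y_0,k)$. On the other hand, $\varphi^2$ acts on $k^{\mathcal S}(-1)$ by $r^2\neq1$.

Hence the generalized $r^2$-eigenspace of $\varphi^2$ in the complex for $mr$ is quasi-isomorphic to $C(k^{\mathcal S})[-1]$, where $C$ is formed over $\Sigma$. By Theorem \ref{ihara}, under \eqref{H} the complex $\Wh C(k^{\mathcal S})_\rb$ has cohomology only in degree $s$.

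By Deuring's correspondence, $\mathcal S$ is the adelic double coset space of the projective unit group of the quaternion algebra. So $C(k^{\mathcal S})$ computes the cohomology of a union of quotients of $\prod_{v\in\Sigma}\mathcal T_v$. At principal level $N$, one of these is the quotient by $\Delta_m(N)$. This gives the analogue of \eqref{nondeg} for $i<s$. By strong approximation, the rest of the proof of Theorem \ref{MT} applies without change and proves the first assertion.

Now suppose that all prime factors of $mN$ are good. The index of $\Delta_m(N)$ in $\Delta_m$ is prime to $p$, so by the first assertion we may take $N=1$ and $Q=\emptyset$. Irreducible $\rb$ contribute only in degree $s$. By Proposition \ref{sphere} for $mr$ and the Jacquet--Langlands correspondence, the localization of $k^{\mathcal S}$ at $\omega\oplus1$ consists of the constant functions. These contribute only in degree zero.
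\end{proof}

\end{document}
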